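# Pattern Matching with $k$ Edits Below the Landau–Vishkin Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** In pattern matching with $k$ edits, one looks for the fragments of a length-$n$ text that are at edit distance at most $k$ from a length-$m$ pattern. Landau and Vishkin solved this problem in $O(nk)$ time in the 1980s. Later algorithms, up to the recent $\tilde O(n+\frac nm k^3)$-time algorithm of Kociumaka, are polynomially faster only for $k<\sqrt m$. We give a deterministic algorithm that runs in $\tilde O(n+nk^{6/5}/m^{1/5})$ time. It improves polynomially on both bounds whenever $m^{4/9+\varepsilon}\le k\le m^{1-\varepsilon}$. For $k=\sqrt m$, where both bounds are about $\frac nm k^3$, it takes $\tilde O(\frac nm k^{2.8})$ time. The main new tool crosses a $\Delta\times\Delta$ tile of the Landau–Vishkin table in $\tilde O(\Delta)$ time.

## 1 Introduction

Approximate pattern matching asks for the fragments of a text $T$ of length $n$ that are within distance $k$ of a pattern $P$ of length $m$. The usual distances are the Hamming distance, which counts substitutions, and the edit distance, which also allows insertions and deletions. For both, an $O(nk)$-time algorithm has been known since the 1980s.

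For the Hamming distance, this bound was superseded long ago. Amir et al. [2] achieved $\tilde O(n\sqrt k)$ time, and Gawrychowski and Uznański [11] achieved $\tilde O(n+nk/\sqrt m)$.

For the edit distance, the $O(nm)$-time algorithm of Sellers [20] was followed by the $O(nk)$-time algorithm of Landau and Vishkin [16]. Further progress concerned small $k$. After work of Sahinalp and Vishkin [19], Cole and Hariharan [9] obtained $O(n+\frac nm k^4)$ time. They expected $3$ to be the right exponent of $k$. Charalampopoulos, Kociumaka and Wellnitz [7] lowered the exponent to $3.5$, and Kociumaka [14] has just lowered it to $3$. He asks what happens for $m^{1/3+\varepsilon}\le k\le m^{1-\varepsilon}$, and whether the exponent can be reduced further.

Bounds of the same two kinds, $O(nk)$ and $O(n+\frac nm k^4)$, were obtained by Charalampopoulos et al. [4] for circular pattern matching with mismatches. Subsequent work on circular matching with edits [5, 8] takes the Landau–Vishkin bound as a benchmark.

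Two facts motivate this paper: **(i)** to our knowledge, $O(nk)$ has not been improved polynomially for any $k\ge\sqrt m$, and **(ii)** the combined bound $\min(nk,\,n+\frac nm k^3)$ is a natural candidate for the true complexity of the problem. We show that this candidate is not optimal. For $k\ge m^{4/9}$ we solve the problem in
$$\tilde O\big(nk\cdot(k/m)^{1/5}\big)$$
time. For smaller $k$ we obtain no improvement over [14].

**Our approach.** The Landau–Vishkin algorithm fills a table of $O(nk)$ furthest-reaching points. We cut it into $\Delta\times\Delta$ tiles and compute only their boundaries, as Masek and Paterson [17] did for the ordinary dynamic-programming table. Here the points of one tile may be scattered over the whole pattern, so we cannot simply tabulate tiles. Instead, we process a tile with $\tilde O(\Delta)$ queries for distances of value $O(\Delta)$ (Section 3).

These queries can be answered quickly if $P$ and $T$ consist of $O(k)$ fragments of a short *dictionary* (Section 5). The construction uses distance matrices for grammar symbols, as in Hermelin et al. [13], and fast products of Monge matrices that need to be correct only up to a threshold [7, 10, 12, 21]. It also uses the "few matches or almost periodicity" principle [3, 6] and a shifting argument in the spirit of [9].

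Finally, we use samples and marking as in [3, 4], with a distinction between frequent and rare strings similar to that of [2]. Either few parts of the text need to be verified, or a short dictionary exists (Section 6). A related connection between occurrences and compressibility appears in [15].

## 2 Preliminaries

Strings are indexed from $0$, and $S[i..j)$ denotes the fragment $S[i]\cdots S[j-1]$. A string $S$ has *period* $q$ if $S[t]=S[t+q]$ whenever both letters exist. We write $\mathrm{ed}$ for the edit distance. The *indel distance* is its variant without substitutions. An *$h$-edit occurrence* of $X$ is a fragment at edit distance at most $h$ from $X$. The notation $\tilde O$ hides factors polylogarithmic in the lengths of the strings.

> **$k$-Edit Matching Problem**
>
> **Input:** A text $T$ of length $n$, a pattern $P$ of length $m$, and an integer $1\le k\le m$.
>
> **Output:** For each $y\in[0..n]$, the value $\min_s \mathrm{ed}(P,T[s..y))$, if it is at most $k$.

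The length $\mathrm{lcp}$ of the longest common prefix of two fragments can be computed in constant time after near-linear preprocessing. The same holds for suffixes.

### 2.1 The Alignment Graph

We pad $T$ on both sides with infinitely many copies of a new letter. The *alignment graph* of a string $X$ has vertices $(x,y)$, with *row* $x\in[0..|X|]$ and *column* $y\in\mathbb Z$. From $(x,y)$, edges of weight $1$ lead down to $(x+1,y)$, right to $(x,y+1)$, and left to $(x,y-1)$. If $X[x]=T[y]$, a *match edge* of weight $0$ leads to $(x+1,y+1)$. Let $d_X(y,y')$ be the distance from $(0,y)$ to $(|X|,y')$.

**Lemma 1.**

(a) If $y\le y'$, then $d_X(y,y')$ is the indel distance of $X$ and $T[y..y')$, and it is attained without left edges. If $y\ge y'$, it equals $|X|+y-y'$.

(b) We have $d_X(y,y')\ge\big|y'-y-|X|\big|$. Changing $y$ or $y'$ by one changes $d_X(y,y')$ by at most one.

(c) We have $d_{XX'}(y,y'')=\min_{y'}\big(d_X(y,y')+d_{X'}(y',y'')\big)$.

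(d) If $y_1\le y_2$ and $y_1'\le y_2'$, then $d_X(y_1,y_1')+d_X(y_2,y_2')\le d_X(y_1,y_2')+d_X(y_2,y_1')$.

*Proof.* For (a), label each vertex $(x,t)$ with the value claimed for $d_{X[0..x)}(y,t)$. Each label is attained by a path, which needs no left edges if $t\ge y$. Along any edge, the label grows by at most the weight of the edge. Hence the labels are the distances. Parts (b) and (c) follow from the definition. For (d), the graph is planar, so the two paths on the right-hand side share a vertex, where we can exchange their tails. ∎

> **Indel-Match Problem**
>
> **Input:** $T$, $P$ and $k$ as above.
>
> **Output:** For each $y\in[0..n]$, the value $D(y)=\min_{s\text{ even}}d_P(s,y)$, if it is at most $k$.

Let $\hat S$ be the string $S$ with a new letter $\diamond$ inserted after each letter. The following reduction is standard; see [21].

**Lemma 2.** For the pattern $\hat P$ and the text $\hat T$, we have $D(2y)=2\min_s\mathrm{ed}(P,T[s..y))$.

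*Proof.* By Lemma 1(a), starting columns outside $[0..2y]$ do not help. It remains to show that the indel distance of $\hat X$ and $\hat Y$ is $2\,\mathrm{ed}(X,Y)$. Every edit can be simulated by two indels.

Conversely, no match edge leaves a vertex $(x,t)$ with $x+t$ odd. So between consecutive vertices with $x+t$ even, a path without left edges takes either one match edge or two edges of weight $1$. Map these vertices to $(\lceil x/2\rceil,\lceil t/2\rceil)$. A step of the first kind becomes a match or disappears. A step of the second kind becomes at most one edit. ∎

### 2.2 Anatomy of the Landau–Vishkin Table

A *cell* is a pair $u=(i,j)\in\mathbb Z^2$, with $\mathrm{cost}(u)=i+j$ and $\mathrm{diag}(u)=j-i$. Cells are ordered coordinatewise. A *state* $(x,u)$ represents the vertex $(x,x+\mathrm{diag}(u))$ of the alignment graph of $P$, reached at cost $\mathrm{cost}(u)$.

Edges act on states as follows. A match edge keeps the cell, a down or left edge increments $i$, and a right edge increments $j$. We write $(x,u)\leadsto(x',v)$ if a sequence of edges leads from the first state to the second. Cells never decrease along such a sequence, and $u\le v$ implies $(x,u)\leadsto(x,v)$.

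**Lemma 3.** Let $x\le x''\le x'$.

(a) We have $(x,u)\leadsto(x',v)$ if and only if
$$\mathrm{cost}(u)+d_{P[x..x')}\big(x+\mathrm{diag}(u),\,x'+\mathrm{diag}(v)\big)\le\mathrm{cost}(v).\tag{1}$$

(b) If $(x,u)\leadsto(x',v)$, then $(x,u)\leadsto(x'',v)$ and $(x'',u)\leadsto(x',v)$.

*Proof.* A sequence from $(x,u)$ to $(x',v)$ is a path of weight $\mathrm{cost}(v)-\mathrm{cost}(u)$, which gives (1). If (1) holds, a shortest path ends in a cell $v'$ with the same diagonal as $v$ and no greater cost. Then $v'\le v$, which proves (a). For (b), the sequence visits row $x''$ in a cell $w$ with $u\le w\le v$. ∎

For a set $U$ of states, let $F_U(v)$ be the largest $x$ such that $(x,v)$ is reachable from $U$, or $-\infty$ if there is none. This function is non-decreasing in $v$. The *Landau–Vishkin table* is $F=F_U$ for $U=\{(0,u):\mathrm{cost}(u)=0\}$. The value $D(y)$ is the least cost of a cell $v$ with $\mathrm{diag}(v)=y-m$ and $F(v)=m$.

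For $i+j\ge0$, the table obeys the classical recurrence [16, 18]
$$F(i,j)=x+\mathrm{lcp}\big(P[x..m),\,T[x+j-i..\infty)\big),\tag{2}$$
where $x=0$ if $i+j=0$, and $x=\min\big(m,\max(F(i-1,j)+1,\,F(i,j-1))\big)$ otherwise.

## 3 An $\tilde O(\Delta)$-time Algorithm for a Tile

Fix an integer $1\le\Delta\le k$ and let $h=2\Delta$. In this section we assume that we have an *oracle*. This is a family of strings, called *blocks*, that supports two operations in $\tilde O(1)$ time:

- decompose a given fragment of $P$ into $\tilde O(1)$ blocks;
- return $\min(d_X(y,y'),h+1)$ for a given block $X$ and given columns $y,y'$.

For integers $a,b$ with $a+b\ge0$, the *tile* $(a,b)$ is the set of cells $[a\Delta..(a+1)\Delta]\times[b\Delta..(b+1)\Delta]$. Within a tile we name cells by local coordinates from $[0..\Delta]$. The cells $(i,0)$ and $(0,j)$ are its *entries*, and the cells $(i,\Delta)$ and $(\Delta,j)$ are its *exits*.

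> **Tile Problem**
>
> **Input:** A tile and the values of $F$ at its entries.
>
> **Output:** The values of $F$ at its exits.

The *strip* of an interval $I\subseteq[0..\Delta]$ is $I\times[0..\Delta]$. Let $U$ be a set of states with cells in this strip and rows at most $x$. The *front* of $U$ in row $x$ consists of the minimal cells $v$ of the strip for which $(x,v)$ is reachable from $U$. It is an antichain, so it has at most $|I|$ cells. We identify it with the corresponding states in row $x$. Since cells never decrease, $U$ and its front reach the same states of the strip in all rows $x'\ge x$.

**Lemma 4.** Given a front $S$ in row $x$ in the strip of $I$, and a row $x'\ge x$, we can compute the front of $S$ in row $x'$ in $\tilde O(|I|)$ time.

*Proof.* By advancing one block at a time, we may assume that $P[x..x')$ is a block. Let $\mathrm{val}(u,v)$ be the left-hand side of (1). Costs within a tile differ by at most $h$. Hence the oracle tells us whether $\mathrm{val}(u,v)\le\mathrm{cost}(v)$, and gives the exact value if so. Call $u\in S$ *best* for $v$ if it minimizes $\mathrm{val}(u,v)$ over $S$.

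For $i\in I$, let $v_i$ be the least cell of $\{i\}\times[0..\Delta]$ that is reachable in row $x'$. It suffices to find all the cells $v_i$. If $v_i$ exists and $i<i'\in I$, then $v_{i'}$ exists and has a smaller diagonal.

We use the divide-and-conquer search for monotone minima (cf. [1]). Sort $S$ by diagonal. A recursive call receives an interval $J\subseteq I$ and a contiguous part $S'$ of $S$ that contains a best cell for every existing $v_i$ with $i\in J$. For the median $c$ of $J$, we find $v_c$ by binary search, trying all of $S'$ at each step.

If $v_c$ does not exist, we recurse only on the indices $i>c$. Otherwise, we find a cell $u\in S'$ that is best for $v_c$. For the indices $i<c$ we keep the cells of $S'$ with diagonal at least $\mathrm{diag}(u)$. For the indices $i>c$ we keep those with diagonal at most $\mathrm{diag}(u)$.

To justify this, let $i<c$, and let $u'\in S'$ be best for $v_i$ with $\mathrm{diag}(u')<\mathrm{diag}(u)$. Lemma 1(d) gives
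$$\mathrm{val}(u',v_c)+\mathrm{val}(u,v_i)\le\mathrm{val}(u',v_i)+\mathrm{val}(u,v_c).$$
Since $u$ is best for $v_c$, it is also best for $v_i$. The case $i>c$ is symmetric. On each of the $O(\log(|I|+1))$ levels of the recursion, the sets $S'$ have total size $O(|I|)$. ∎

**Lemma 5.** Given a front $S$ in the strip of $I$, we can compute $F_S(i,\Delta)$ for all $i\in I$ in $\tilde O(|I|)$ time.

*Proof.* Let $c$ be the median of $I$. By Lemmas 3(b) and 4, binary search finds $x^*=F_S(c,\Delta)$ in $\tilde O(|I|)$ time. For the indices $i<c$, we recurse with the cells of $S$ whose first coordinate is below $c$. For the indices $i>c$, there are three cases.

- If $x^*=-\infty$, all cells of $S$ have first coordinate above $c$, and we recurse with $S$.
- If $x^*=m$, all the answers equal $m$.
- Otherwise, let $S'$ be the front of $S$ in row $x^*+1$. The cell $(c,\Delta)$ is unreachable in this row, so all cells of $S'$ have first coordinate above $c$. We recurse with $S'$ and use $F_S(i,\Delta)=\max(x^*,F_{S'}(i,\Delta))$.

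Each of the two recursive calls concerns a strip of at most half the width. ∎

Lemmas 4 and 5 also hold with the two coordinates exchanged. The only change in the proofs is that the order of the diagonals is reversed.

**Lemma 6.** The Tile problem can be solved in $\tilde O(\Delta)$ time.

*Proof.* A sequence of edges from a cell of cost $0$ to a cell $v$ of the tile visits some entry $u\le v$, in a row at most $F(u)$. By Lemma 3(b), it follows that $F(v)=\max(F_U(v),F_{U'}(v))$, where
$$U=\{(F(i,0),(i,0)):i\in[0..\Delta]\},\qquad U'=\{(F(0,j),(0,j)):j\in[0..\Delta]\}.$$
By symmetry, it suffices to compute $F_U$ at the exits. Write $x_i=F(i,0)$, so that $x_0\le\dots\le x_\Delta$.

Build a balanced binary tree of intervals over $[0..\Delta]$. For a node $I$, let $U_I$ consist of the states of $U$ with $i\in I$. Let $S_I$ be the front of $U_I$ in row $x_{\max I}$, taken in the whole tile. The cell $(\max I,0)$ is reachable in this row, so no minimal cell has a larger first coordinate. Thus **$S_I$ lies in the strip of $I$**.

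Suppose that $I$ has left child $I_1$ and right child $I_2$. We advance $S_{I_1}$ to row $x_{\max I}$ in the strip of $I$ by Lemma 4, add $S_{I_2}$, and keep the minimal cells. This gives $S_I$ in $\tilde O(|I|)$ time.

Next, for each non-root node $I$, we apply Lemma 5 to $S_I$ in the strip of the parent of $I$. For $i\ge\max I$ we have $F_{U_I}(i,\Delta)\ge x_{\max I}$, and therefore $F_{U_I}(i,\Delta)=F_{S_I}(i,\Delta)$. The interval $[0..i]$ is the union of the leaf $\{i\}$ and the left siblings of the nodes on its path to the root. Hence $F_U(i,\Delta)$ is the maximum of $\tilde O(1)$ computed values.

Finally, $F_U(\Delta,j)\ge x_\Delta$ for every $j$. We obtain these values by applying Lemma 5, with the coordinates exchanged, to the front of the root. The nodes have total length $\tilde O(\Delta)$, which bounds the running time. ∎

**Proposition 7.** Given an oracle, Indel-Match can be solved in $\tilde O\big((n+m)(k/\Delta+\Delta)\big)$ time.

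*Proof.* Let $N=n+m$. The output depends on cells of cost at most $k$ whose coordinates are at most $N$. We first use (2) to compute $F$ at all cells with cost in $[0..\Delta]$ and coordinates at most $N+\Delta$. This takes $O(N\Delta)$ time.

Every other relevant cell lies in a tile $(a,b)$ with $0\le a+b\le k/\Delta$ and $a,b\le N/\Delta$. There are $O(Nk/\Delta^2)$ such tiles, and we apply Lemma 6 to them in order of increasing $a+b$. If $a+b=0$, the values at the entries are already known. Otherwise, the entries are exits of the tiles $(a-1,b)$ and $(a,b-1)$.

Call a tile *mixed* if $F<m$ at its least cell and $F=m$ at its greatest cell. By monotonicity, there is at most one mixed tile for each value of $b-a$. We fill the mixed tiles using (2), in $O(N\Delta)$ total time. In any other tile, $F=m$ holds everywhere or nowhere. A binary search along each diagonal now gives the output. ∎

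## 4 Algorithmic Tools

### 4.1 Queries on Fragments

We preprocess $P$ and $T$, with $O(n+m)$ letters of padding, in $\tilde O(n+m)$ time. A suffix array with range successor queries then finds, in $\tilde O(1)$ time, the first exact occurrence of a given fragment at or after a given position of $T$.

After such preprocessing, the following result of Charalampopoulos, Kociumaka and Wellnitz [6] is also available. We use the form collected in [8, Section 2].

**Lemma 8 ([6]).** Let $X$ and $Y$ be fragments with $|Y|<\frac32|X|$, and let $1\le h\le|X|$. In $\tilde O(h^4)$ time we can compute one of the following:

(a) the starting positions of all $h$-edit occurrences of $X$ in $Y$, of which there are $O(h^2)$;

(b) integers $\rho$ and $1\le q\le|X|/(128h)$ such that $X$ is within $2h$ edits of a string with period $q$, and all these starting positions are within distance $24h$ of $\rho+q\mathbb Z$.

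### 4.2 Products of Monge Matrices

The *densities* of a matrix $A$ are the numbers $A[s,t+1]+A[s+1,t]-A[s,t]-A[s+1,t+1]$. The matrix is *Monge* if they are all non-negative. We call an integer Monge matrix *tame* if adjacent entries differ by at most one.

Gawrychowski, Gorbachev and Kociumaka [10], extending work of Tiskin [21], represent a Monge matrix by its first row, its first column and its non-zero densities. Given two such $w\times w$ matrices with $\delta$ non-zero densities, they compute their $(\min,+)$-product in $\tilde O(w+\delta)$ time. The product is again Monge, and its entries can be accessed in logarithmic time.

**Lemma 9.** Suppose that we have $\tilde O(1)$-time access to the entries of two tame $w\times w$ matrices. Their $(\min,+)$-product is tame. In $\tilde O(w)$ time we can store it so that its entries are accessible in logarithmic time, without further access to the factors.

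*Proof.* Taking minima preserves the bound on adjacent entries, so the product is tame. Any rectangular sum of densities telescopes to four entries of the matrix. Hence the densities of a tame matrix sum to at most $2w$, and the non-zero ones can be found by binary searches within rows. We then apply [10]. ∎

## 5 An Oracle for Strings with a Short Dictionary

In this section we assume that $T$ has a suffix $B$, the *dictionary*, and that each of $P$ and $T$ is given as a concatenation of $O(k)$ fragments of $B$, called *phrases*.

The *lower blocks* are the fragments of $B$ given by the nodes of a balanced binary tree over its letters. There are $O(|B|)$ of them, of total length $\tilde O(|B|)$. Splitting each phrase of $P$ into lower blocks writes $P$ as a sequence of $\tilde O(k)$ lower blocks. The *upper blocks* are given by the $\tilde O(k)$ internal nodes of a balanced binary tree over this sequence.

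Every block is a letter, of height $0$, or a concatenation of two blocks of smaller height. The maximum height $H$ is logarithmic. Descending from the block $P$ therefore implements the first operation of the oracle.

For the second operation, let $W=(2H+1)h=\tilde O(h)$. For a fixed block $X$, the *profile* of a column $y$ is the function
$$t\mapsto\min\big(d_X(y,y+|X|+t),\,h+1\big).$$
Columns $y$ and $y'$ are *equivalent* if $y+s$ and $y'+s$ have the same profile for all $|s|\le W$. A column $y$ is *void* if, for all $|s|\le W$, the profile of $y+s$ is constantly $h+1$.

A *cover* of a set of columns consists of a list of intervals of length at most $h$ and a lookup procedure. For any column of the set, the procedure takes $\tilde O(1)$ time and either correctly reports that the column is void or returns an equivalent column in a listed interval. The *size* of the cover is the number of intervals.

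### 5.1 Covers for Long Blocks

**Lemma 10.** Let $X$ be a block of length $\lambda\ge100W$, and let $I$ be an interval of at most $\lambda/8$ columns. A cover of $I$ of size $\tilde O(h^3)$ can be built in $\tilde O(h^4)$ time.

*Proof.* Let $I^+$ be $I$ extended by $W$ in both directions. Let $z=\max I^+$ and $Y=T[\min I^+..z+\lambda+h)$, so that $|Y|<\frac32\lambda$. Call a pair $(y,y')$ *cheap* if $y\in I^+$ and $d_X(y,y')\le h$. For a cheap pair, $T[y..y')$ is an $h$-edit occurrence of $X$ in $Y$, with $y\le z$ and $y'\ge z+\lambda/2$. We apply Lemma 8 to $X$ and $Y$.

*The non-periodic case.* In case (a), a column of $I$ is void unless it is within distance $W$ of one of $O(h^2)$ listed positions. These neighbourhoods give a cover of size $\tilde O(h^2)$.

*The periodic case.* In case (b), call a column *plausible* if it is within distance $W+24h$ of $\rho+q\mathbb Z$. All other columns of $I$ are void.

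A *defect* of a string $S$ is a position $t$ with $S[t]\ne S[t+q]$. If $S$ is within $e$ edits of a string with period $q$, it cannot have $e+1$ defects that are pairwise more than $q$ apart. Indeed, the fragments $S[t..t+q]$ would be disjoint, and the edits would leave one of them intact.

We scan $X$ greedily: pick the next defect with an lcp query, skip the following $q$ positions, and repeat. Let $Z_X$ consist of the at most $2h$ picked positions together with $0$ and $\lambda$. Every defect of $X$ is within distance $q$ of $Z_X$.

We scan $T$ in the same way, rightwards from $z$ and leftwards from $z-1$. Each scan stops after $3h+1$ picks, or on getting more than $q$ positions outside $Y$. Let $Z_T$ be the set of picked positions. For a cheap pair $(y,y')$, the fragment $T[y..y')$ is within $3h$ edits of a string with period $q$. So if the right scan makes $3h+1$ picks, its last pick $t$ satisfies $y'\le t+q$. If the left scan makes $3h+1$ picks, its last pick $t$ satisfies $t<y$. In all cases, every defect of $T$ in $[y-q..y']$ is within distance $q$ of $Z_T$.

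Let $L=12hq$ and $K=\{\beta-\alpha:\alpha\in Z_X,\ \beta\in Z_T\}$. Note that $|K|=O(h^2)$.

**Claim.** Let $(y,y')$ be a cheap pair with $y$ at distance more than $L$ from $K$, and let $\sigma\in\{-q,q\}$. Then $d_X(y+\sigma,y'+\sigma)\le d_X(y,y')$.

*Proof.* Take a shortest path from $(0,y)$ to $(\lambda,y')$ without left edges. Its vertices $(x,t)$ satisfy $y\le t\le y'$ and $|t-x-y|\le h$. Colour a vertex red if $x$ is within distance $2q$ of $Z_X$, and blue if $t$ is within distance $2q$ of $Z_T$. Both ends of the path are red. Moreover:

- at a vertex that is not red, $X[x-q]=X[x]=X[x+q]$;
- at a vertex that is not blue, $T[t-q]=T[t]=T[t+q]$.

By the assumption on $y$, the rows of a red vertex and a blue vertex differ by more than $L-4q-h$. In particular, no vertex has both colours.

Consider two vertices of different colours with only uncoloured vertices between them. The path between them has more than $L-4q-2h\ge(h+1)(q+2)$ match edges, in at most $h+1$ runs. So it contains $q$ consecutive match edges whose vertices are all uncoloured. Choose one such *link* for each such pair of vertices.

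Removing the links leaves parts that alternately have no blue vertex and no red vertex. The first and last parts have no blue vertex. Translate the parts without blue vertices by $(0,\sigma)$, and the other parts by $(-\sigma,0)$. By the equalities above, match edges remain match edges. A link can be translated by either vector.

Consider a link from $v$ to $v+(q,q)$. Let the part before it be translated by $\tau_1$ and the part after it by $\tau_2$, so that $\tau_2-\tau_1=\pm(q,q)$. If the sign is negative, the translated parts meet at $v+\tau_1$. If it is positive, the two translates of the link join them at no cost. We obtain a path of the same weight from $(0,y+\sigma)$ to $(\lambda,y'+\sigma)$. ∎

Apply the claim in both directions. It shows that columns $y,y+q\in I$ are equivalent whenever both are at distance more than $L+W$ from $K$.

The cover lists the plausible columns within distance $L+W+q$ of $K\cup\{\min I\}$. Let $y\in I$ be a plausible column that is not listed, and let $p$ be its predecessor in $K\cup\{\min I\}$. The lookup returns the column of $(p+L+W\,..\,p+L+W+q]$ that is congruent to $y$ modulo $q$. This column is listed. It is equivalent to $y$, because all columns from it to $y$ lie in $I$ and are at distance more than $L+W$ from $K$.

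It remains to bound the size. There are $O(h^2)$ neighbourhoods, each of length $O(hq+W)$. If $q\le W$, this length is $\tilde O(h^2)$. If $q>W$, the plausible columns in a neighbourhood form $O(h)$ intervals of length $O(W)$. In both cases, $\tilde O(h)$ intervals of length at most $h$ suffice for each neighbourhood. ∎

### 5.2 Covers for All Blocks

**Lemma 11.** In $\tilde O(k^2h^4+|B|^2)$ time we can build a cover of $\mathbb Z$ for every block. These covers have total size $\tilde O(k^2h^3+|B|^2/h)$.

*Proof.* Fix a block $X$. The *context* of a column $y$ is $T[y-W..y+|X|+W+h)$. By Lemma 1(a,b), columns with equal contexts are equivalent.

If the context of $y$ lies within one phrase, then $y$ is equivalent to a known column in the suffix $B$ of $T$. If it lies within the padding, then $y$ is equivalent to $n+W$. We list these columns using $O(|B|/h+1)$ intervals.

Every other context crosses one of the $O(k)$ phrase boundaries, counting the two ends of $T$. The corresponding columns lie in $O(k)$ intervals of length $O(|X|+W)$. A binary search among the boundaries determines which case applies to a given column.

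If $X$ is a lower block or $|X|<100W$, we list these intervals in full, which adds $\tilde O(k|X|/h+k)$ to the size. Otherwise, we split each of them into $O(1)$ parts and apply Lemma 10, which adds $\tilde O(kh^3)$.

The lower blocks contribute $\tilde O(|B|^2/h+k|B|)$ in total, and the upper blocks contribute $\tilde O(k|B|/h+k^2h^3)$. The size bound follows from $k|B|\le k^2h+|B|^2/h$. The construction time is $\tilde O(h)$ times this bound. ∎

### 5.3 Computing the Distances

A *patch* for $X$ with centre $y$ and radius $w$ is a tame matrix $A$, indexed by $[-w..w]^2$, such that
$$\min(A[s,t],\,h+1)=\min\big(d_X(y+s,\,y+|X|+t),\,h+1\big).$$
If $w\le W$, then $A$ is also a patch for every centre equivalent to $y$, and the constant matrix $h+1$ is a patch for every void centre.

**Lemma 12.** An oracle can be built in $\tilde O(n+m+k^2h^4+|B|^2)$ time.

*Proof.* Let $w_\ell=W-2h\ell$, so that $h\le w_\ell\le W$ for $\ell\in[0..H]$. We process the blocks by increasing height and maintain this invariant: for a processed block of height $\ell$ and any centre, we have $\tilde O(1)$-time access to a patch of radius $w_\ell$. By Lemma 1(b), the invariant provides the second operation of the oracle.

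If $X$ is a letter, then $d_X(y,y')$ equals $1+|y'-y|$, decreased by $2$ if $y<y'$ and $X$ occurs in $T[y..y')$. These values can be computed on demand. They form tame matrices by Lemma 1(b,d).

Now let $X=X'X''$ have height $\ell\ge1$. For each interval of its cover, with first column $y$, we store a patch with centre $y$ and radius $w_\ell+h$. To compute it, we take patches of radius $w_\ell+2h=w_{\ell-1}$ for $X'$ with centre $y$ and for $X''$ with centre $y+|X'|$. We multiply them by Lemma 9 and restrict the product to radius $w_\ell+h$.

The result is a patch by Lemma 1(c), for two reasons. All entries are non-negative, so entries above $h$ cannot contribute to a sum of at most $h$. Also, by Lemma 1(b), a path of weight at most $h$ that starts at index $s$ passes from $X'$ to $X''$ at an index within $h$ of $s$.

To access a patch with an arbitrary centre, we use the lookup of the cover. For a void centre we use the constant matrix. Otherwise we obtain an equivalent centre $y+o$, where $0\le o<h$ and a patch $A$ with centre $y$ is stored. We then use the entries $A[s+o,t+o]$. This access involves no recursion, so its cost does not grow with $\ell$.

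Each stored patch takes $\tilde O(h)$ time to compute, and Lemma 11 bounds their number. ∎

Together with Proposition 7, this gives the result of the section.

**Proposition 13.** If $P$ and $T$ are given as concatenations of $O(k)$ fragments of a suffix $B$ of $T$, then for every $\Delta\in[1..k]$, Indel-Match can be solved in time
$$\tilde O\big((n+m)(k/\Delta+\Delta)+k^2\Delta^4+|B|^2\big).$$

## 6 An $\tilde O(n+nk^{6/5}/m^{1/5})$-time Algorithm

We return to arbitrary strings and to the edit distance. Assume for now that $m^{4/9}\le k\le m/2$, and set
$$r=\lceil m/k\rceil,\qquad \Delta=\lceil(m/k)^{1/5}\rceil.$$
Then $\Delta\le k$, $r\le\Delta^5$ and $\Delta^4=O(k)$. In particular, $m\le k\Delta^5$ and $r=O(k\Delta)$.

**Lemma 14.** Let $n\le4m$ and $z\in[0..n]$. In $\tilde O(k^2\Delta^4)$ time we can either solve $k$-Edit Matching or compute all of the following:

- a string $B$ of length $\tilde O(k\Delta^2)$;
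- a fragment $T'$ of $T$ that contains every $k$-edit occurrence $T[s..e)$ of $P$ with $s\le z\le e$;
- factorizations of $P$ and $T'$ into $O(k)$ fragments of $B$.

*Proof.* Split the positions of $T$ into $O(r)$ *zones* of $k$ consecutive positions, and let $M=\lceil r/\Delta\rceil\le\Delta^4$. A string is *frequent* if it has exact occurrences starting in at least $M$ zones, and *rare* otherwise. Prefixes of frequent strings are frequent. Using the queries of Section 4.1, we can classify a fragment of $P$ and list up to $M$ of its zones in $\tilde O(M)$ time.

We parse $P$ from left to right. At each step, binary search finds the longest frequent prefix $V$ of the remaining pattern with $|V|\le r$. We take $V$ to be empty if there is none. A non-empty $V$ becomes a phrase. If $|V|<r$ and a letter $c$ follows, then $c$ also becomes a phrase, and we record the rare fragment $Vc$ as a *sample*. We stop when $P$ is exhausted or $2k$ samples have been recorded. At most $k+1$ steps record no sample, so there are $O(k)$ steps, and they take $\tilde O(kM)$ time.

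*Case 1: there are $2k$ samples.* The samples are disjoint, so a $k$-edit occurrence matches at least $k$ of them exactly. If the occurrence starts at $s$, a matched sample from position $p$ of $P$ starts within distance $k$ of $s+p$ in $T$.

For each sample and each zone where it occurs, the compatible values of $s$ thus lie in at most four zones. We give a mark to each of those. At most $8kM$ marks are given, and a zone where an occurrence starts receives at least $k$. Hence at most $8M$ zones need to be verified. The occurrences starting in one zone use $O(k)$ diagonals, so the Landau–Vishkin algorithm finds their ends and costs in $O(k^2)$ time. The total is $O(k^2M)=O(k^2\Delta^4)$.

*Case 2: there are fewer samples.* Then $P$ consists of $f=O(k)$ phrases, each of them a single letter or a frequent string of length at most $r$. Each frequent phrase has a list of $M$ zones out of $O(r)$. For any subfamily of these lists, some zone therefore belongs to an $\Omega(1/\Delta)$ fraction of them. Choosing such zones greedily, we hit all lists with $\tilde O(\Delta)$ zones, in $\tilde O(kM\Delta)=\tilde O(m)$ time.

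Let $B$ be the concatenation of the chosen zones, each extended by up to $r$ letters to the right, followed by the single-letter phrases. Every phrase of $P$ occurs in $B$ at a known position, and
$$|B|=\tilde O(\Delta(k+r))=\tilde O(k\Delta^2).$$

A *piece* is a substring of $B$ or a single letter. Every $k$-edit occurrence of $P$ is a concatenation of at most $f+2k$ pieces, and so are its prefixes and suffixes. Starting at $z$, we take the longest possible piece $f+2k$ times going right, and likewise going left, stopping at the ends of $T$. Substrings of pieces are pieces, so this greedy choice reaches at least as far as any other.

The resulting fragment $T'$ therefore contains all the required occurrences. It can be computed in $\tilde O(m+|B|)$ time with suffix trees of $B$ and of its reverse. Finally, we append the $O(k)$ single-letter pieces of $T'$ to $B$. ∎

It remains to cut a long text into short ones and to combine the results.

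**Theorem 15.** For $m^{4/9}\le k\le m\le n$, the $k$-Edit Matching problem can be solved deterministically in $\tilde O(nk^{6/5}/m^{1/5})$ time. Together with [14], this gives $\tilde O(n+nk^{6/5}/m^{1/5})$ time for all $1\le k\le m\le n$.

*Proof.* If $k>m/2$, the $O(nk)$-time algorithm meets the bound. If $k<m^{4/9}$, then $k^3\le m^{4/5}k^{6/5}$, so the $O(n+\frac nm k^3\log^2k)$-time algorithm of [14] meets the second bound. This is our only use of [14].

In the remaining range, every $k$-edit occurrence $T[s..e)$ has length between $m/2$ and $3m/2$. Hence $s\le z\le e$ for some multiple $z$ of $\lceil m/2\rceil$, and the occurrence lies within distance $2m$ of $z$. For each of the $O(n/m)$ choices of $z$, we apply Lemma 14 to the part of $T$ within that distance.

If the lemma returns $B$ and $T'$, we apply Proposition 13 to the pattern $\hat P$, the text $\widehat{T'B}$, the dictionary $\hat B$ and the threshold $2k$. By Lemma 2, the answers for the end positions in $T'$ solve $k$-Edit Matching for $T'$. Since $|B|=\tilde O(k\Delta^2)=\tilde O(m)$, the running time is
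$$\tilde O\big(mk/\Delta+m\Delta+k^2\Delta^4+|B|^2\big)=\tilde O(k^2\Delta^4)=\tilde O(m^{4/5}k^{6/5}).$$

For each end position in $T$, we return the least value found over all $z$. Every value found is the cost of an occurrence in $T$, and every $k$-edit occurrence is considered for some $z$. The output is therefore correct, and the total time is $\tilde O(\frac nm\cdot m^{4/5}k^{6/5})$. ∎

Starting positions of occurrences are obtained by reversing both strings. Two questions remain open. One is whether $\frac nm k^3$ can also be beaten for $m^{1/3+\varepsilon}\le k\le m^{4/9}$. The other is whether tiles can speed up the $\tilde O(nk)$-time decision algorithm for circular pattern matching with edits [5].
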